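# De Polignac's conjecture for a third of the even numbers, and the distribution of prime gaps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that at least one third of the even numbers occur infinitely often as the difference of consecutive primes. The previous proportion was below one per cent, and one third is the limit suggested by the parity problem. We also prove that every limiting distribution of the normalized gaps $(p_{n+1}-p_n)/\log p_n$ has positive density on asymptotically at least half of the positive axis. In particular, at least half of the positive reals are limit points of the normalized gaps. Finally, for all $\lambda>0$ and $m\ge0$, a positive proportion of the intervals $(n,n+\lambda\log n]$ contain exactly $m$ primes. All results are unconditional.

## 1. Introduction

Let $d_n=p_{n+1}-p_n$. Goldston, Pintz and Yıldırım [GPY] proved that, for each $\eta>0$, a positive proportion of $n$ satisfy $d_n\le\eta\log p_n$. Two conjectures lie behind their work. De Polignac's conjecture says that every positive even number equals $d_n$ infinitely often. The Poisson conjecture (see [Ga]) says that $d_n/\log p_n$ has limiting density $e^{-t}$. We make progress on both.

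### 1.1 De Polignac numbers

Let $\mathcal D$ be the set of integers that equal $d_n$ for infinitely many $n$. Pintz [P1] deduced from Zhang's theorem that $\mathcal D$ has positive lower density.

Suppose every admissible $k$-tuple has infinitely many translates containing two primes. Granville, Kane, Koukoulopoulos and Lemke Oliver [GKKL] showed that a proportion at least $\frac2{k-1}\prod_{p\le k}(1-1/p)$ of the even numbers are then differences of primes infinitely often. With $k=50$ from [Po], this is about $1/177$. The improvements to bounded gaps announced in 2026 ([St] and subsequent preprints) leave it below $1/100$. The formula reaches $1/3$ at $k=3$, which is known only under the generalized Elliott–Halberstam conjecture [Po].

**Theorem 1.** *At least one third of the even numbers belong to $\mathcal D$. More precisely, uniformly for intervals $I\subset[0,\infty)$,*
$$\#(\mathcal D\cap I)\ge\Big(\frac13-o(1)\Big)\frac{|I|}2\qquad(|I|\to\infty).$$

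In an admissible tuple, the graph joining entries that are incongruent modulo $3$ is bipartite. The parity heuristic (see [Po]) therefore predicts that sieve methods cannot produce even one element of $\mathcal D$ outside $6\mathbb Z$. In this heuristic sense the constant $1/3$ is the best that sieve methods can give.

### 1.2 The distribution of normalized gaps

Erdős conjectured that the set $\mathbb L$ of limit points of $d_n/\log p_n$ contains every positive real. The lower density of $\mathbb L$ was shown to be at least $1/8$ by Banks, Freiberg and Maynard [BFM], at least $1/4$ by Pintz [P2], and at least $1/3$ by Merikoski [Me]. These proofs use the Erdős–Rankin construction. They produce only a sparse set of gaps, so they say nothing about the limiting distribution.

Let $\nu_X$ be the probability measure that gives mass $1/\pi(X)$ to $d_n/\log p_n$ for each $p_n\le X$. A *limit law* is a weak limit of $\nu_X$ along some sequence $X\to\infty$. The family $\nu_X$ is tight by the prime number theorem. The sieve upper bound for prime pairs shows that every limit law has a bounded density (compare [GPY, Theorem 2]). We write $|S|$ for the Lebesgue measure of a set of reals $S$.

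**Theorem 2.** *Let $f$ be the density of any limit law, and let $S=\{t\ge0:f(t)>0\}$.*

*(a) $|S\cap[0,T]|\ge T/3$ for every $T>0$.*

*(b) $|S\cap I|\ge(\frac12-o(1))|I|$ uniformly for intervals $I\subset[0,\infty)$ with $|I|\to\infty$. In particular, $\mathbb L$ has lower density at least $1/2$.*

*(c) If $b>3a\ge0$, then $a\log p_n<d_n<b\log p_n$ for $\gg_{a,b}\pi(X)$ primes $p_n\le X$, for all large $X$.*

The case $a=0$ of (c) is the main theorem of [GPY]. Part (c) also implies that $d_n>C\log p_n$ for a positive proportion of $n$, for every $C$. I recall this last consequence being announced in [O2], and I do not claim it as new.

### 1.3 Two further results

**Theorem 3.** *For every $\lambda>0$, every integer $m\ge0$ and all large $X$,*
$$\#\{n\le X:\pi(n+\lambda\log n)-\pi(n)=m\}\gg_{\lambda,m}X.$$

This is the order of magnitude predicted by the Poisson law. Freiberg [Fr] obtained $X^{1-o(1)}$. Mastrostefano [Ms] obtained a positive proportion when $\lambda$ is small in terms of $m$. The case $m=0$ amounts to the large-gap statement just mentioned.

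**Theorem 4.** *For each $r\ge1$ there is $\delta>0$ with the following property. For all but $O_r(N^{r-\delta})$ of the admissible tuples $(h_1,\dots,h_r)$ of distinct integers in $[1,N]$, there are infinitely many $n$ such that more than $r/4$ of the numbers $n+h_i$ are prime.*

There are $\gg_r N^r$ admissible tuples. The Maynard–Tao theorem [Ma] applies to all of them, but gives only about $\frac14\log r$ primes.

### 1.4 The sieve theorem

All four results follow from one statement. Write $L=\log x$, $H=\lfloor TL\rfloor$ and $[H]=\{1,\dots,H\}$. Given $r$ and $k$, a *configuration* is an $r$-tuple $(\mathcal H_1,\dots,\mathcal H_r)$ of disjoint $k$-element subsets of $[H]$ whose union is admissible, that is, misses a residue class modulo every prime. An integer $n$ *realizes* the configuration if

* more than $r/4$ of the sets $n+\mathcal H_i$ contain a prime, and
* every prime in $n+[H]$ lies in one of the sets $n+\mathcal H_i$.

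**Theorem 5.** *For each $r\ge1$ and $T>0$ there are $k=k(r,T)$ and $c=c(r,T)>0$ such that the following holds for all large integers $x$. For every family $\mathcal F$ of configurations, at least*
$$c\,\big(\#\mathcal F/L^{rk}\big)^2x$$
*integers $n\in(x,2x]$ realize some member of $\mathcal F$.*

When $r=4$, a realization gives two *consecutive* primes lying in different sets $n+\mathcal H_i$.

**Sources of the ideas.** The second-moment argument that spreads primes over the parts of a tuple comes from [BFM, P2]. The use of Chen's sieve to pass the threshold $1/4$ is Merikoski's [Me]. The existence of one realization, which suffices for Theorems 1 and 4, is close to what those papers prove. Using a squared divisor sum to suppress primes is an idea I take from [O1] and, as I recall it, [O2]. Removing the weight by Cauchy's inequality follows [GPY].

There are three new ingredients:

* one weight, with controlled second moment, that both creates primes in a tuple and removes them from the rest of a window of length $T\log x$ (§4);
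* the combinatorial arguments giving Theorems 1 and 4 (§5);
* a sharp density theorem for sets of reals that meet every four-point difference set (§6), which rests on a polynomial argument of Karasev and Petrov [KP].

## 2. Correlations of divisor sums

In §§2–4, $x\to\infty$ while all other parameters are fixed. Estimates are uniform in shifts from $[H]$. A quantity is *negligible* if it is $O_C(L^{-C})$ for every $C$. We write $\mathbb E_n$ for the average over $x<n\le2x$, $1_{\mathbb P}$ for the indicator of the primes, and $\omega(d)$ for the number of prime factors of $d$.

For a finite set $\mathcal K$ occupying $N_p(\mathcal K)$ classes modulo $p$, put
$$\mathfrak S(\mathcal K)=\prod_p\Big(1-\frac{N_p(\mathcal K)}p\Big)\Big(1-\frac1p\Big)^{-\#\mathcal K}.$$
For admissible $\mathcal K$ of bounded size, $\mathfrak S(\mathcal K)\gg1$. We need a known relative form of Gallagher's average [Ga].

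**Lemma 6.** *For fixed $s$ and for $\mathcal K\subset[H]$ of bounded size,*
$$\sum_{\mathcal S\subset[H]\setminus\mathcal K,\ \#\mathcal S=s}\mathfrak S(\mathcal K\cup\mathcal S)=(1+o(1))\,\mathfrak S(\mathcal K)\frac{H^s}{s!}.$$

*Proof.* By induction it suffices to treat $s=1$, and we may assume $\mathcal K$ is admissible. For $h\notin\mathcal K$, the ratio $\mathfrak S(\mathcal K\cup\{h\})/\mathfrak S(\mathcal K)$ is the product over $p$ of
$$r_p(h)=\frac{1-N_p(\mathcal K\cup\{h\})/p}{(1-N_p(\mathcal K)/p)(1-1/p)}.$$
Each $r_p$ has period $p$, has mean $1$, and satisfies $0\le r_p\le(1-1/p)^{-1}$.

Put $w=\frac12\log H$. For $p>w$ we have $r_p(h)=1+O(p^{-2})$, unless $p$ divides $\prod_{h'\in\mathcal K}(h-h')$. There are $O(\log H/\log w)=o(w)$ such exceptional primes, and each contributes $1+O(1/w)$. So $\prod_{p>w}r_p(h)=1+o(1)$.

The function $\prod_{p\le w}r_p$ has mean $1$, period $H^{1/2+o(1)}$ and size $O(\log w)$. Its sum over $[H]\setminus\mathcal K$ is therefore $(1+o(1))H$. ∎

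Put
$$y=\exp((\log L)^2),\qquad P=\prod_{p\le y}p,\qquad V=\prod_{p\le y}(1-1/p).$$
Then $y>H$, and $L^{O(1)}/y$ is negligible. A *divisor sum of level $\theta$* is a function
$$u(m)=1_{(m,P)=1}\sum_{d\mid m}\lambda(d),$$
where $\lambda$ is supported on squarefree $d\le x^\theta$ coprime to $P$, and $|\lambda(d)|\le C^{1+\omega(d)}$ for a fixed $C$. Such a function is periodic, with mean value
$$M(u)=V\sum_d\lambda(d)/d.$$
A product of divisor sums is a divisor sum, and the levels add. We also put $M(1_{\mathbb P})=(\pi(2x)-\pi(x))/x\sim1/L$.

**Lemma 7.** *Let $\mathcal K\subset[H]$ have bounded size, and let functions $u_h$ $(h\in\mathcal K)$ satisfy one of the following:*

*(i) all are divisor sums, with levels summing to less than $1$;*

*(ii) one is $1_{\mathbb P}$, and the others are divisor sums with levels summing to less than $1/2$.*

*Then, up to a negligible error,*
$$\mathbb E_n\prod_{h\in\mathcal K}u_h(n+h)=\mathfrak S(\mathcal K)\prod_{h\in\mathcal K}M(u_h).$$

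*Proof.* Consider (ii). Write $\mathcal K=\{h_0,\dots,h_s\}$ with $u_{h_0}=1_{\mathbb P}$. Expand the other factors as sums over $d_i\mid n+h_i$, with coefficients $\lambda_i(d_i)$. Since $y>H$, only pairwise coprime $d_i$ contribute.

Put $d=d_1\cdots d_s$, $Q=\prod_{i\ge1}(n+h_i)$ and $t=\lceil(\log L)^2\rceil$. The Bonferroni inequalities give
$$1_{(Q,P)=1}=\sum_{e\mid(Q,P),\ \omega(e)<t}\mu(e)+O\Big(\sum_{e\mid(Q,P),\ \omega(e)=t}1\Big).$$
Here $e\le y^t=x^{o(1)}$. The conditions $d_i\mid n+h_i$ and $e\mid Q$ place the prime $n+h_0$ in exactly $N^*(e)=\prod_{p\mid e}(N_p(\mathcal K)-1)$ reduced classes modulo $de$.

Replace the contribution of each class by $M(1_{\mathbb P})/\varphi(de)$. Let $\Delta(q)\ll1/\varphi(q)$ be the largest error made in this way for a class modulo $q$. The total error is
$$\ll\sum_{q\le x^{1/2-\eta}}\mu^2(q)\,C^{\omega(q)}\Delta(q)$$
for some fixed $C$ and $\eta>0$. This is negligible by Cauchy's inequality and the Bombieri–Vinogradov theorem.

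Next, $\sum\prod_i|\lambda_i(d_i)|/\varphi(d_i)\ll L^{O(1)}$, while
$$\sum_{e\mid P,\ \omega(e)\ge t}\frac{N^*(e)}{\varphi(e)}\le2^{-t}\prod_{p\le y}\Big(1+\frac{2s}{p-1}\Big)$$
is negligible. We may therefore discard the Bonferroni error and complete the sum over $e$ to
$$\prod_{p\le y}\Big(1-\frac{N_p(\mathcal K)-1}{p-1}\Big)=\mathfrak S(\mathcal K)V^s\big(1+O(1/y)\big).$$
All prime factors of the $d_i$ exceed $y$. So dropping their coprimality and replacing $\varphi(d_i)$ by $d_i$ costs $L^{O(1)}/y$. This proves case (ii).

In case (i) we argue in the same way, but count integers. There are $\prod_{p\mid e}N_p(\mathcal K)$ classes modulo $de$, each of density $1/(de)+O(1/x)$. ∎

For a smooth compactly supported function $F$ on $[0,\infty)$, put
$$\Lambda_F(m)=1_{(m,P)=1}\sum_{d\mid m}\mu(d)F(\log d/L).$$
If $F$ is supported in $[0,\theta]$, this is a divisor sum of level $\theta$.

**Lemma 8.** *For fixed $j\ge1$ we have $M(\Lambda_{F_1}\cdots\Lambda_{F_j})\ll1/L$. Moreover,*
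$$L\,M(\Lambda_F)\to-F'(0),\qquad L\,M(\Lambda_F\Lambda_G)\to\int_0^\infty F'G'.$$

*Proof.* We use the standard Fourier method (compare [Po]). For $t\ge0$ write $F_i(t)=\int\widehat F_i(\xi_i)e^{-z_it}\,d\xi_i$, where $z_i=1+\mathrm i\xi_i$ and $\widehat F_i$ decays rapidly. For nonempty $I\subset\{1,\dots,j\}$ put $z_I=\sum_{i\in I}z_i$. The mean equals
$$\int V\prod_{p>y}\Big(1+\sum_I(-1)^{\#I}p^{-1-z_I/L}\Big)\prod_i\widehat F_i(\xi_i)\,d\xi_i.$$
The Euler product is $O(L^{O(1)})$, so we may restrict to $|\xi_i|\le L^{1/2}$. In that range $|z_I|(\log y)/L=o(1)$, and the pole of $\zeta$ gives
$$\prod_{p>y}(1-p^{-1-z_I/L})^{-1}=(1+o(1))\,VL/z_I.$$
Our Euler product is $1+O(1/y)$ times the product of these expressions raised to the powers $(-1)^{\#I}$. Since $\sum_I(-1)^{\#I}=-1$, we obtain
$$L\,M(\Lambda_{F_1}\cdots\Lambda_{F_j})\to\int\prod_Iz_I^{(-1)^{\#I+1}}\prod_i\widehat F_i(\xi_i)\,d\xi_i.$$
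The integral converges absolutely because $\operatorname{Re}z_I\ge1$. For $j=1$ the kernel is $z_1$. For $j=2$ it is $z_1z_2/(z_1+z_2)=\int_0^\infty z_1z_2e^{-(z_1+z_2)t}dt$. The two limits follow. ∎

## 3. A majorant for prime pairs with constant below 4

We use the linear sieve in the following form [FI, Chapters 11–12]. Let $z$ be a fixed power of $x$, and let $2\le s\le4$. There are weights $|\lambda^\pm(d)|\le1$, supported on squarefree $d\le z^s$ composed of primes in $(y,z)$, with two properties. First, $\sum_{d\mid m}\lambda^+(d)$ and $\sum_{d\mid m}\lambda^-(d)$ are upper and lower bounds for the indicator that $m$ has no prime factor in $(y,z)$. Second, uniformly in $s$,
$$\sum_d\frac{\lambda^+(d)}d\le(F_+(s)+o(1))\prod_{y<p<z}\Big(1-\frac1p\Big),\qquad
\sum_d\frac{\lambda^-(d)}d\ge(F_-(s)-o(1))\prod_{y<p<z}\Big(1-\frac1p\Big).$$
Here
$$F_-(s)=\frac{2e^\gamma}s\log(s-1)\quad(2\le s\le4),\qquad
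F_+(s)=\frac{2e^\gamma}s\Big(1+\int_2^{s-1}\frac{\log(v-1)}v\,dv\Big)\quad(3\le s\le4).$$

The next lemma is a perturbative form of Chen's argument. It gains a term of order $\eta^2$ and loses one of order $\eta^3$, so no numerical integration is needed.

**Lemma 9.** *There are absolute constants $\vartheta\in(0.45,0.5)$ and $A<4$, and divisor sums $g_0,g_1,g_2$ of levels $\vartheta,\frac1{10},\frac7{10}$ with means $O(1/L)$, such that for large $x$*
$$1_{\mathbb P}(m)1_{\mathbb P}(m')\le1_{\mathbb P}(m)g_0(m')+g_1(m)g_2(m')\qquad(m,m'>x),\tag{1}$$
$$M(1_{\mathbb P})M(g_0)+M(g_1)M(g_2)\le A/L^2.\tag{2}$$

*Proof.* Let $0<\eta\le1/3$, and put $\alpha=1/(3+\eta)$, $D=x^\vartheta$ and $z=D^\alpha$. Then $1-2\alpha\le2/5$ and $z>x^{1/20}$. Let $\mathcal Q$ be the set of primes in $[z,D^{1-2\alpha})$, and let $w(m)$ count the primes of $\mathcal Q$ dividing $m$. Let $R(m)$ be the indicator that $m$ has no prime factor below $z$.

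Take upper weights $\lambda^+$ with $z^s=D$. For each $p\in\mathcal Q$ take lower weights $\lambda_p^-$ with $z^s=D/p$; here $2\le s\le2+\eta$. Fix a smooth $F$ supported in $[0,1/20]$ with $F(0)=1$. Define
$$g_0(m)=1_{(m,P)=1}\Big(\sum_{d\mid m}\lambda^+(d)-\frac12\sum_{p\in\mathcal Q,\ p\mid m}\ \sum_{d\mid m}\lambda_p^-(d)\Big),\qquad g_1=\Lambda_F^2,\qquad g_2=\frac12\binom w3g_1.$$
These have the stated levels. We have $g_0\ge R\,(1-w/2)$ and $g_1\ge R$, so
$$g_0+g_2\ge R\Big(1-\frac w2+\frac12\binom w3\Big)\ge0.$$
The middle expression equals $1$ at primes exceeding $x$, and so does $g_1$. Since $g_1,g_2\ge0$, inequality (1) follows.

By Mertens' theorem, and partial summation with $p=D^t$,
$$M(g_0)\log D\le2+2\int_2^{2+\eta}\frac{\log(v-1)}v\,dv-\int_\alpha^{1-2\alpha}\frac{\log((1-t)/\alpha-1)}{t(1-t)}\,dt+o(1).$$
After the substitution $t=1-\alpha v$, the right side becomes
$$2-\int_2^{2+\eta}\frac{\log(v-1)}v\Big(\frac1{1-\alpha v}-2\Big)dv+o(1).$$
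The bracket is at least $1/2$, and $\log(v-1)/v\ge(v-2)/6$. Hence $M(g_0)\log D\le2-\eta^2/24+o(1)$.

By Lemma 8, $L\,M(g_1)\to c_0=\int F'^2$, which does not depend on $\eta$ or $\vartheta$. No prime of $\mathcal Q$ divides a modulus of $g_1$, and $\sum_{p\in\mathcal Q}1/p\to\log(1+\eta)$. Thus $0\le M(g_2)\le\eta^3M(g_1)$. Also $M(g_0)\ge-M(g_2)$, so all three means are $O(1/L)$.

Therefore $L^2$ times the left side of (2) is at most
$$(2-\eta^2/24)/\vartheta+c_0^2\eta^3+o(1).$$
Choose $\eta$ with $c_0^2\eta^3<\eta^2/12$, and then choose $\vartheta$ close enough to $1/2$. ∎

## 4. Proof of Theorem 5

### 4.1 The weight

Put $\theta=(\frac12-\vartheta)/3<1/60$. Fix a smooth function $\Phi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, and put $\kappa=\int\Phi'^2$. Let $J$ be a large integer. For $1\le j\le J$ define
$$b_j=\frac1J\Lambda_{\Phi(2^j\,\cdot)},\qquad\beta_j=\frac{\kappa2^j}{J^2},\qquad\beta=\sum_{j=1}^J\beta_j.$$
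Then $b_j$ has level $2^{-j}$, and $b_j(p)=1/J$ for primes $p>x$. The derivatives of the functions $\Phi(2^j\,\cdot)$ vanish at $0$, and their supports overlap in sets of measure zero. So Lemma 8 gives
$$L\,M(b_j)\to0,\qquad L\,M(b_jb_{j'})\to\beta_j1_{j=j'}.\tag{3}$$

Let $b=\sum_jb_j$, which equals $1$ at large primes. Up to sign, our weight will be the square of a truncation of
$$\prod_{h\in\mathcal H}b(n+h)\prod_{h\in[H]\setminus\mathcal H}\big(1-b(n+h)\big).$$

A *labelling* is a map $\ell:[H]\to\{0,\dots,J\}$. Its support is $\{h:\ell(h)\ne0\}$, and its cost is $\sigma(\ell)=\sum_{h\in\operatorname{supp}\ell}2^{-\ell(h)}$. For $\mathcal I\subset\mathcal K\subset[H]$ and a bounded function $\psi$ vanishing on $[\theta,\infty)$, put
$$Z[\mathcal I,\mathcal K,\psi](n)=\sum_{\ell:\ \mathcal K\cap\operatorname{supp}\ell=\mathcal I}\psi(\sigma(\ell))\prod_{h\in\operatorname{supp}\ell}\big(-b_{\ell(h)}(n+h)\big).$$
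A contributing labelling has total level less than $\theta$. Its support has size at most $2^J\theta$, which is bounded as $x\to\infty$.

Let $\tau$ be a random variable equal to $2^{-j}$ with probability $\beta_j/\beta$. Let $\sigma_i$ be a sum of $i+\Pi$ independent copies of $\tau$, where $\Pi$ is an independent Poisson variable of mean $T\beta$. We write $\mathbf E$ for expectations involving these variables.

**Lemma 10.** *Let $\mathcal K$ have bounded size and let $i=\#\mathcal I$. Suppose the functions $u_h$ $(h\in\mathcal K\setminus\mathcal I)$ satisfy (i) or (ii) of Lemma 7, with the bound on their total level reduced by $2\theta$. Then, up to a negligible error,*
$$\mathbb E_n\,Z[\mathcal I,\mathcal K,\psi](n)^2\prod_{h\in\mathcal K\setminus\mathcal I}u_h(n+h)=\mathfrak S(\mathcal K)\,e^{T\beta}\Big(\frac\beta L\Big)^i\big(\mathbf E\,\psi(\sigma_i)^2+o(1)\big)\prod_{h\in\mathcal K\setminus\mathcal I}M(u_h).$$

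*Proof.* Expand the square as a sum over pairs $\ell,\ell'$. Put $\mathcal S=(\operatorname{supp}\ell\cup\operatorname{supp}\ell')\setminus\mathcal K$ and $s=\#\mathcal S$. Then $s$ is bounded, and each $\mathcal S$ arises from $O(1)$ pairs. There are $L^{O(1)}$ terms in all, so we may apply Lemma 7 to each.

The term of $(\ell,\ell')$ equals $\psi(\sigma(\ell))\psi(\sigma(\ell'))\,\mathfrak S(\mathcal K\cup\mathcal S)\prod M(u_h)$ times one mean for each site in $\mathcal I\cup\mathcal S$. By (3), the product of these last means is $o(L^{-i-s})$ if $\ell\ne\ell'$. If $\ell=\ell'$, it is
$$L^{-i-s}\Big(\prod_{h\in\mathcal I\cup\mathcal S}\beta_{\ell(h)}+o(1)\Big).$$
Sum over $\mathcal S$ using Lemma 6. The result is $\mathfrak S(\mathcal K)L^{-i}\prod M(u_h)$ times
$$\sum_{s\ge0}\frac{T^s}{s!}\sum_{j_1,\dots,j_{i+s}}\beta_{j_1}\cdots\beta_{j_{i+s}}\,\psi(2^{-j_1}+\dots+2^{-j_{i+s}})^2+o(1).$$
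The double sum equals $\beta^ie^{T\beta}\,\mathbf E\,\psi(\sigma_i)^2$. ∎

### 4.2 Primes under the weight

Since $A<4$, we can fix absolute constants $a>0$ and $\rho$ with
$$\frac14<\rho<\frac1{A+1/a}.$$
Put $k=\lceil a\beta\rceil$ and $K=rk$. For $\sigma\ge0$ define
$$\chi_0(\sigma)=\max(0,1-\sigma/\theta),\qquad\chi_{i+1}(\sigma)=\frac1J\sum_{j=1}^J\chi_i(\sigma+2^{-j}).$$
These functions take values in $[0,1]$ and vanish on $[\theta,\infty)$. Also $|\chi_0-\chi_1|\le1/(\theta J)$.

We have $\mathbf E\tau=\kappa/(J\beta)$, and $\beta\to\infty$ with $J$. So $\mathbf E\sigma_i\ll_{r,T}1/J$ for $i\le K$. It follows that
$$\mathbf E\chi_0(\sigma_K)^2\to1,\qquad\mathbf E\chi_1(\sigma_{K-1})^2\to1\qquad(J\to\infty).\tag{4}$$

For an admissible $K$-element set $\mathcal H\subset[H]$, put $Z_{\mathcal H}=Z[\mathcal H,\mathcal H,\chi_0]$. If $n+h$ is prime, then every $b_j(n+h)$ equals $1/J$, and we can sum over the label of $h$. This gives three identities for $n>x$:

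* If $h\in\mathcal H$ and $n+h$ is prime, then $Z_{\mathcal H}(n)=-Z[\mathcal H\setminus\{h\},\mathcal H,\chi_1](n)$.
* If $h\ne h'$ lie in $\mathcal H$ and $n+h$, $n+h'$ are both prime, then $Z_{\mathcal H}(n)=Z[\mathcal H\setminus\{h,h'\},\mathcal H,\chi_2](n)$.
* If $h\in[H]\setminus\mathcal H$ and $n+h$ is prime, then $Z_{\mathcal H}(n)=Z[\mathcal H,\mathcal H\cup\{h\},\chi_0-\chi_1](n)$.

Write $\varepsilon_J$ for any quantity that tends to $0$, uniformly in the shifts, when first $x\to\infty$ and then $J\to\infty$. By Lemma 10 and (4),
$$\mathbb E_nZ_{\mathcal H}(n)^2=(1+\varepsilon_J)\,\mathfrak S(\mathcal H)e^{T\beta}(\beta/L)^K.\tag{5}$$
Let $\Pr$ be the probability measure on the integers of $(x,2x]$ proportional to $Z_{\mathcal H}(n)^2$.

The first identity, Lemma 10 and (4) give
$$\Pr(n+h\text{ prime})=(1+\varepsilon_J)/\beta\qquad(h\in\mathcal H).\tag{6}$$

For pairs, use the second identity and then apply (1). Lemma 10 applies to both resulting terms, since $\vartheta<\frac12-2\theta$ and $\frac8{10}<1-2\theta$. By (2),
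$$\Pr(n+h,\ n+h'\text{ both prime})\le(A+\varepsilon_J)/\beta^2\qquad(h\ne h'\text{ in }\mathcal H).\tag{7}$$

The third identity, Lemma 10 and Lemma 6 give
$$\sum_{h\in[H]\setminus\mathcal H}\Pr(n+h\text{ prime})\le\frac T{(\theta J)^2}+\varepsilon_J=\varepsilon_J.\tag{8}$$

Now let $\mathcal H$ be the union of a configuration, and let $Y_i$ count the primes in $n+\mathcal H_i$. By (6) and (7), $Y_i$ has mean $a+\varepsilon_J$ and second moment at most $a+Aa^2+\varepsilon_J$. Cauchy's inequality gives
$$\Pr(Y_i>0)\ge\frac1{A+1/a}+\varepsilon_J.$$
Fix $J=J(r,T)$ so large that, for all large $x$, this probability is at least $\rho$, the sum in (8) is at most $\frac12(\rho-\frac14)$, and the factor $1+\varepsilon_J$ in (5) is at least $\frac12$. This fixes $k$.

The number of $i$ with $Y_i>0$ is at most $r$ and has mean at least $\rho r$. It therefore exceeds $r/4$ with probability at least $\rho-\frac14$. By (8), the configuration is realized with probability at least $\frac12(\rho-\frac14)$. Hence, by (5),
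$$\mathbb E_n\,Z_{\mathcal H}(n)^2\,1_{n\text{ realizes the configuration}}\gg_{r,T}L^{-K}.\tag{9}$$

### 4.3 Removing the weight

Put $\Omega(n)=\sum_{\mathcal H}Z_{\mathcal H}(n)^2$, summed over all admissible $K$-element subsets of $[H]$. We claim that $\mathbb E_n\Omega(n)^2\ll1$.

Expand $\Omega^2$ as a sum over two sets $\mathcal H,\mathcal H'$ and four labellings. Let $\mathcal S$ be the union of the four supports. It has bounded size and contains $\mathcal H\cup\mathcal H'$, so each $\mathcal S$ arises from $O(1)$ terms. In each term the total level is less than $4\theta<1$, and each site of $\mathcal S$ carries a product of between one and four of the $b_j$. By Lemmas 7 and 8, the term has average $O(\mathfrak S(\mathcal S)L^{-\#\mathcal S})$, up to a negligible error. Lemma 6 with $\mathcal K=\emptyset$ now proves the claim.

Let $\mathcal G$ be the set of $n\in(x,2x]$ that realize a member of $\mathcal F$. Each $\mathcal H$ is the union of $O(1)$ configurations. Summing (9) over $\mathcal F$ and applying Cauchy's inequality,
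$$\#\mathcal F\cdot L^{-K}\ll\mathbb E_n\,\Omega(n)1_{\mathcal G}(n)\ll(\#\mathcal G/x)^{1/2}.$$
This proves Theorem 5. ∎

## 5. Proofs of Theorems 1 and 4

Take $T=1$ and let $\mathcal F$ consist of one fixed configuration. Theorem 5 shows that it is realized in $(x,2x]$ for every large $x$. We combine this with a theorem of Erdős [Er].

**Box theorem.** *For all $r,k$ there are $C,\delta>0$ with the following property. Any subset of a product of $r$ sets of size $N$ that has at least $CN^{r-\delta}$ elements contains a product of $r$ sets of size $k$.*

### Proof of Theorem 1

Call two sets of integers *separated* if they are disjoint and no element of one differs from an element of the other by a member of $\mathcal D$. Let $k=k(4,1)$, $W=\prod_{p\le4k}p$ and $k_1=kW$.

**Claim.** *There are no four pairwise separated sets of $k_1$ even integers whose union misses a residue class modulo $3$.*

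Suppose there were. From each set choose $k$ elements that are congruent modulo $W$. The $4k$ chosen integers occupy one class modulo $2$, at most two classes modulo $3$, and at most four classes modulo each prime $5\le p\le4k$. So they form an admissible set, and after a translation the four subsets form a configuration.

Each realization gives consecutive primes $n+h$ and $n+h'$, with $h,h'$ in different parts. Some pair $(h,h')$ occurs for infinitely many $n$. Then $|h-h'|\in\mathcal D$, a contradiction. This proves the Claim.

Let $q$ be the largest integer such that, for every $N$, the set $6\mathbb Z$ contains $q$ pairwise separated sets of size $N$. By the Claim, $1\le q\le3$. Choose $k_2\ge k_1$ such that $6\mathbb Z$ does not contain $q+1$ pairwise separated sets of size $k_2$.

Let $\varepsilon>0$, and let $N$ be large in terms of $\varepsilon$ and $k_2$. Fix pairwise separated sets $A_1,\dots,A_q\subset6\mathbb Z$ of size $N$. For even $t$ exceeding the diameter of $\bigcup A_i$, put
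$$\delta_{ij}(t)=N^{-2}\,\#\{(u,v)\in A_i\times A_j:\ t+v-u\in\mathcal D\}.$$
We show that
$$\sum_{i=1}^q\delta_{i1}(t)\ge1-\varepsilon\qquad\text{if }6\mid t\text{ or }q=3,\tag{10}$$
$$\sum_{i,j=1}^2\delta_{ij}(t)\ge1-\varepsilon\qquad\text{if }q=2.\tag{11}$$

Suppose (10) fails. Then at least $\varepsilon N^{q+1}$ points of $A_1\times\dots\times A_q\times(t+A_1)$ have no two coordinates differing by a member of $\mathcal D$. The box theorem gives $q+1$ pairwise separated sets of size $k_2$. If $6\mid t$, this contradicts the choice of $k_2$. If $q=3$, it contradicts the Claim, since the sets lie in the classes $0$ and $t$ modulo $3$.

If (11) fails, the same argument applied to $A_1\times A_2\times(t+A_1)\times(t+A_2)$ contradicts the Claim.

Now let $I$ be a long interval. For $c\in\{0,2,4\}$, let $D_c$ be the proportion of the integers $t\equiv c\pmod6$ in $I$ that belong to $\mathcal D$. The shifts $v-u$ are bounded multiples of $6$. So the average of $\delta_{ij}(t)$ over these $t$, omitting boundedly many small ones, is $D_c+o(1)$ uniformly as $|I|\to\infty$. Up to errors of at most $\varepsilon+o(1)$, (10) and (11) give the following lower bounds.

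| | $D_0$ | $D_2$ | $D_4$ |
|---|---|---|---|
| $q=1$ | $1$ | $0$ | $0$ |
| $q=2$ | $1/2$ | $1/4$ | $1/4$ |
| $q=3$ | $1/3$ | $1/3$ | $1/3$ |

Every row sums to $1$. Thus $\#(\mathcal D\cap I)\ge(1-3\varepsilon-o(1))|I|/6$, and $\varepsilon$ is arbitrary. ∎

### Proof of Theorem 4

Let $k=k(r,1)$ and $W=\prod_{p\le rk}p$, and take $C,\delta$ from the box theorem. Suppose there are at least $CW^rN^{r-\delta}$ exceptional admissible tuples. Then at least $CN^{r-\delta}$ of them are coordinatewise congruent modulo $W$. These contain a product $\mathcal H_1\times\dots\times\mathcal H_r$ of $k$-element sets.

The $\mathcal H_i$ are disjoint, because every tuple has distinct entries. Modulo each $p\le rk$, their union occupies the same classes as a single admissible tuple. So they form a configuration, and it is realized by infinitely many $n$. For each such $n$, some tuple in the product has more than $r/4$ of the numbers $n+h_i$ prime. One tuple occurs for infinitely many $n$, so it is not exceptional. This is a contradiction. ∎

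## 6. Sets meeting every four-point difference set

Say that $S\subset[0,\infty)$ has the *four-point property* if, for all reals $t_1\le t_2\le t_3\le t_4$, some difference $t_j-t_i$ with $i<j$ lies in $S$. Merikoski [Me, §1.1] proved that a measurable set with this property satisfies
$$|S\cap[0,T]|\ge T/3\qquad(T>0).\tag{12}$$
We determine the best asymptotic constant.

**Proposition 11.** *If $S$ is measurable and has the four-point property, then $|S\cap I|\ge(\frac12-o(1))|I|$ uniformly for intervals $I\subset[0,\infty)$ with $|I|\to\infty$.*

The set of $t\ge0$ within $1/4$ of an integer shows that $1/2$ is sharp. We first treat the circle. In this section, products over $i<j$ run over $1\le i<j\le4$.

**Lemma 12.** *For each $\varepsilon>0$ there is $c(\varepsilon)>0$ with the following property. If $u_{ij}:\mathbb R/\mathbb Z\to[0,1]$ are measurable with means at least $\frac12+\varepsilon$, then*
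$$\int_{(\mathbb R/\mathbb Z)^4}\prod_{i<j}u_{ij}(t_j-t_i)\,dt\ge c(\varepsilon).$$

*Proof.* We begin with the argument of [KP, proof of Theorem 2]. Let $p$ be a large prime, let $m=\lfloor p/4\rfloor$, and let $C_{ij}\subset\mathbb F_p$ have size $2m$. The polynomial
$$\prod_{i<j}\prod_{a\in C_{ij}}(t_j-t_i-a)$$
has degree $12m$, and its top-degree part is $\prod_{i<j}(t_j-t_i)^{2m}$. By Dyson's constant term identity (proved in [KP]), the coefficient of $(t_1t_2t_3t_4)^{3m}$ is $\pm(4m)!/(m!)^4$. This is nonzero in $\mathbb F_p$, since $4m<p$. By the Combinatorial Nullstellensatz [Al], the polynomial is nonzero at some point of $\mathbb F_p^4$.

It follows that, whenever sets $E_{ij}\subset\mathbb F_p$ have complements of size at most $2m$, the system
$$a_{1j}=a_{1i}+a_{ij}\quad(2\le i<j\le4),\qquad a_{ij}\in E_{ij}\quad(1\le i<j\le4)\tag{13}$$
has a solution, namely $a_{ij}=t_j-t_i$.

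The arithmetic removal lemma [KSV, Sh] gives $c'=c'(\varepsilon)>0$ with the following property. If (13) has fewer than $c'p^3$ solutions, then deleting at most $\varepsilon p/6$ elements from each $E_{ij}$ destroys all solutions. Suppose $\#E_{ij}\ge(\frac12+\frac\varepsilon3)p$ for all $i<j$. For large $p$, the complements would still have size at most $2m$ after such a deletion. So (13) has at least $c'p^3$ solutions. Equivalently, at least $c'p^4$ points $t\in\mathbb F_p^4$ satisfy $t_j-t_i\in E_{ij}$ for all $i<j$.

By convolving with an approximate identity, we may assume the $u_{ij}$ are continuous. The sets $E_{ij}=\{a:u_{ij}(a/p)\ge\varepsilon/3\}$ then have the required size for large $p$. Letting $p\to\infty$ in the Riemann sums proves the lemma with $c(\varepsilon)=c'(\varepsilon/3)^6$, the product of $c'$ and $(\varepsilon/3)^6$. ∎

*Proof of Proposition 11.* Put $B=(0,\infty)\setminus S$ and $b=\limsup_{|I|\to\infty}|B\cap I|/|I|$, the limit superior being over all intervals of $\mathbb R$. Suppose $b=\frac12+2\varepsilon$ with $\varepsilon>0$. Set
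$$c=c(\varepsilon),\qquad\eta=\varepsilon/108,\qquad K=\lceil12/c\rceil,\qquad\delta=c/200.$$
Choose $N_0$ such that $B$ has density at most $b+\eta$ in every interval of length at least $N_0$. Let $N$ be large. Implied constants below do not depend on $N$.

*Step 1: six dense windows.* We choose reals $s_1,\dots,s_4$ such that each function
$$u_{ij}(t)=1_B(s_j-s_i+t)\qquad(i<j)$$
has mean at least $b-3\eta$ on $[-N,N]$.

Take $s_1=0$. Given $s_1,\dots,s_{j-1}$, average over $s_j$ in a very long interval where $B$ has density close to $b$. This yields $s_j$ for which the means of $u_{1j},\dots,u_{j-1,j}$ sum to at least $(j-1)b-\eta$. Each mean is at most $b+\eta$, so each is at least $b-3\eta$.

Put
$$\Gamma(u)=N^{-4}\int_{[0,N]^4}\prod_{i<j}u_{ij}(t_j-t_i)\,dt.$$
It suffices to prove $\Gamma(u)>0$. For then some four points $s_i+t_i$ have all their differences in $B$, contrary to the four-point property.

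*Step 2: an approximate period.* Let $u_{ij}^*$ be the $2N$-periodic function that agrees with $u_{ij}$ on $[-N,N)$. By Parseval's identity, there are at most $6\delta^{-2}$ frequencies $\xi\in\frac1{2N}\mathbb Z$ at which some $u_{ij}^*$ has a Fourier coefficient of modulus at least $\delta$. By Dirichlet's approximation theorem, there is a positive multiple $M$ of $N_0$, bounded independently of $N$, such that $M\xi$ is within $\delta/(2\pi K)$ of an integer for all these $\xi$. Define
$$v_{ij}(t)=\frac1K\sum_{a=0}^{K-1}u_{ij}(t+aM),$$
and define $v_{ij}^*$ from $u_{ij}^*$ in the same way.

Every Fourier coefficient of $u_{ij}^*-v_{ij}^*$ has modulus at most $2\delta$. So convolution with this function has norm at most $4\delta N$ on $L^2(\mathbb R/2N\mathbb Z)$. Thus, whenever $|\phi|,|\psi|\le1$,
$$\Big|\iint_{[0,N]^2}(u_{ij}^*-v_{ij}^*)(t'-t)\,\phi(t)\psi(t')\,dt\,dt'\Big|\le4\delta N^2.$$

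Replace the six factors $u_{ij}^*$ in $\Gamma$ by $v_{ij}^*$ one at a time. When the two variables other than $t_i,t_j$ are fixed, the product of the other five factors has the form $\phi(t_i)\psi(t_j)$. So each replacement changes $\Gamma$ by at most $4\delta$. Since $v_{ij}^*=v_{ij}$ on $[-N,N-KM)$,
$$\Gamma(u)\ge\Gamma(v)-24\delta-O(1/N).\tag{14}$$

*Step 3: applying Lemma 12 locally.* Let $m_{ij}(t)$ be the mean of $v_{ij}$ on $[t,t+M]$. It equals the mean of $u_{ij}$ on $[t,t+KM]$. Hence
$$m_{ij}\le b+\eta,\qquad\int_{-N}^N(b+\eta-m_{ij})\le8\eta N+O(1)\le9\eta N.$$
For uniformly random $t\in[0,N]^4$, the difference $t_j-t_i$ has density at most $1/N$ on $[-N,N]$. By Markov's inequality, $m_{ij}(t_j-t_i)<\frac12+\varepsilon$ with probability at most $9\eta/\varepsilon=1/12$. So for at least half of all $t$, all six local means are at least $\frac12+\varepsilon$.

Fix such a $t$. We have $|v_{ij}(s+M)-v_{ij}(s)|\le1/K$ for every $s$. So on $(-M,M)$, the function $s\mapsto v_{ij}(t_j-t_i+s)$ is within $1/K$ of the $M$-periodic extension of its restriction to $[0,M)$. By Lemma 12, the integrand of $\Gamma(v)$ has mean at least $c-6/K\ge c/2$ on the box $t+[0,M]^4$.

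Averaging over $t$ gives $\Gamma(v)\ge c/4-O(1/N)$. Since $24\delta<c/4$, inequality (14) gives $\Gamma(u)>0$ for large $N$. ∎

## 7. Proofs of Theorems 2 and 3

### Proof of Theorem 2

Let $\nu$ be a limit law with density $f$. Let $B$ be the set of $t>0$ that are Lebesgue density points of $\{f=0\}$, and put $S'=[0,\infty)\setminus B$. Then $S'$ differs from $S$ by a null set, and $\nu(B)=0$. We show that $S'$ has the four-point property.

Suppose not. Since $0\in S'$, there are $t_1<t_2<t_3<t_4$ with all differences in $B$. We may assume $t_1=1$. Put $T=t_4+1$, $k=k(4,T)$ and $W=\prod_{p\le4k}p$. Let $\eta>0$ be smaller than $1$ and than all the differences $t_j-t_i$. For a set $U\subset(0,\infty)$, let $E(U)$ be the set of points
$$(s_{i,a})\in\prod_{i=1}^4[t_i,t_i+\eta]^k$$
such that $s_{j,a'}-s_{i,a}\in U$ for all $i<j$ and all $a,a'$.

For a uniformly random point of this box, $s_{j,a'}-s_{i,a}$ has density at most $1/\eta$ and lies within $\eta$ of $t_j-t_i$. Each $t_j-t_i$ is a density point of $B$. So we can fix $\eta$ small enough that $|E(B)|\ge\frac34\eta^{4k}$.

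Let $\varepsilon>0$ be small. Choose a finite union of intervals $U\subset(0,T)$ whose symmetric difference with $B\cap(0,T)$ has measure less than $\varepsilon$. Then $|E(U)|\ge\frac12\eta^{4k}$. Since $f$ is bounded,
$$\nu(\overline U)\ll\varepsilon.\tag{15}$$

Let $X$ run through the sequence defining $\nu$, and put $x=\lfloor X/3\rfloor$. The set $E(U)$ is Jordan measurable. So its dilate $L\cdot E(U)$ contains $(|E(U)|+o(1))(L/W)^{4k}$ points of $(W\mathbb Z)^{4k}$ with distinct coordinates. Each such point defines a configuration, and each configuration arises at most $(k!)^4$ times.

By Theorem 5, at least $c_1x$ integers $n\in(x,2x]$ realize one of these configurations when $x$ is large. Here $c_1>0$ does not depend on $\varepsilon$. For each such $n$, the set $n+[H]$ contains two consecutive primes whose difference lies in $L\cdot U$. A given pair of primes arises from at most $H$ values of $n$.

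We thus obtain at least $c_1x/H$ prime gaps in $(x,X]$ whose normalized lengths lie within $o(1)$ of $U$. Hence $\nu(\overline U)\ge c_1/(3T)$. This contradicts (15) for small $\varepsilon$, so $S'$ has the four-point property.

Part (a) now follows from (12), and part (b) from Proposition 11. The assertion about $\mathbb L$ holds because almost every point of $S$ lies in the support of $\nu$, and that support is contained in $\mathbb L$.

For (c), apply the four-point property to $0,t,2t,3t$ for each $t\in(a,b/3)$. One of $t,2t,3t$ lies in $S'\cap(a,b)$, so this set has positive measure. Thus $\nu((a,b))>0$ for every limit law $\nu$. If $\nu_X((a,b))\to0$ along some sequence, tightness would give a limit law with $\nu((a,b))=0$. Therefore $\liminf_{X\to\infty}\nu_X((a,b))>0$. ∎

### Proof of Theorem 3

Put $x=\lfloor X/3\rfloor$, $r=4m+1$, $T=2\lambda$, $k=k(r,T)$, $W=\prod_{p\le rk}p$ and $\delta=\lambda/(4rk+2)$. For each $1\le j\le rk$ choose a multiple of $W$ in $[2j\delta L,(2j+1)\delta L]$. Split the chosen integers into $r$ consecutive blocks of size $k$. This gives $\gg L^{rk}$ configurations, so by Theorem 5 there are $\gg x$ integers $n\in(x,2x]$ that realize one of them.

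For such an $n$, let $q_1<\dots<q_s$ be the primes in $n+[H]$. Then $s\ge m+1$, all the $q_i$ are at most $n+\lambda L/2$, and they are spaced at least $\delta L$ apart. For every integer $u\in[q_{s-m},q_{s-m}+\delta L)$ we have
$$q_s\le u+\lambda\log u\le n+H.$$
So $(u,u+\lambda\log u]$ contains exactly the last $m$ of these primes.

Each $n$ gives $\gg L$ such integers $u\le X$, and each $u$ arises from at most $H$ values of $n$. There are therefore $\gg X$ of them. ∎

**Remark.** The $o(1)$ terms in Theorems 1 and 2(b) are ineffective. The proofs do not identify any particular element of $\mathcal D$, or any particular positive real number in $\mathbb L$.

## References

[Al] N. Alon, *Combinatorial Nullstellensatz*, Combin. Probab. Comput. 8 (1999), 7–29.

[BFM] W. D. Banks, T. Freiberg, J. Maynard, *On limit points of the sequence of normalized prime gaps*, Proc. London Math. Soc. 113 (2016), 515–539.

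[Er] P. Erdős, *On extremal problems of graphs and generalized graphs*, Israel J. Math. 2 (1964), 183–190.

[FI] J. Friedlander, H. Iwaniec, *Opera de Cribro*, AMS Colloquium Publications 57, 2010.

[Fr] T. Freiberg, *Short intervals with a given number of primes*, arXiv:1508.00143.

[Ga] P. X. Gallagher, *On the distribution of primes in short intervals*, Mathematika 23 (1976), 4–9.

[GKKL] A. Granville, D. M. Kane, D. Koukoulopoulos, R. J. Lemke Oliver, *Best possible densities of Dickson m-tuples, as a consequence of Zhang–Maynard–Tao*, arXiv:1410.8198.

[GPY] D. A. Goldston, J. Pintz, C. Y. Yıldırım, *Positive proportion of small gaps between consecutive primes*, arXiv:1103.3986.

[KP] R. N. Karasev, F. V. Petrov, *Partitions of nonzero elements of a finite field into pairs*, arXiv:1005.1177.

[KSV] D. Král', O. Serra, L. Vena, *A removal lemma for systems of linear equations over finite fields*, Israel J. Math. 187 (2012), 193–207.

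[Ma] J. Maynard, *Small gaps between primes*, Ann. of Math. 181 (2015), 383–413.

[Me] J. Merikoski, *Limit points of normalized prime gaps*, arXiv:1811.03008.

[Ms] D. Mastrostefano, *Positive proportion of short intervals containing a prescribed number of primes*, arXiv:1812.11784.

[O1] OpenAI, *Improved long gaps between primes*, preprint, 2026.

[O2] OpenAI, *Positive lower density of large prime gaps*, preprint, 2026. (Cited from memory, for attribution only. No result from it is used.)

[P1] J. Pintz, *Polignac numbers, conjectures of Erdős on gaps between primes, arithmetic progressions in primes, and the bounded gap conjecture*, arXiv:1305.6289.

[P2] J. Pintz, *A note on the distribution of normalized prime gaps*, Acta Arith. 184 (2018); arXiv:1510.04577.

[Po] D. H. J. Polymath, *Variants of the Selberg sieve, and bounded intervals containing many primes*, Res. Math. Sci. 1 (2014), Art. 12.

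[Sh] A. Shapira, *A proof of Green's conjecture regarding the removal properties of sets of linear equations*, J. London Math. Soc. 81 (2010), 355–373.

[St] J. Stadlmann, *Bounded gaps between primes*, arXiv:2608.31126.
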